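\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\def\ge{\geqslant}
\def\le{\leqslant}
\def\s{\sigma}
\def\d{\delta}
\def\o{\omega}
\def\Om{\Omega}
\def\L{\Lambda}
\def\i{^{-1}}
\def\<{\langle}
\def\>{\rangle}
\def\ca{\mathcal A}
\def\cb{\mathcal B}
\def\cc{\mathcal C}
\def\cg{\mathcal G}
\def\cm{\mathcal M}
\def\cn{\mathcal N}
\newcommand{\ord}{\mathbf{ord}}
\newcommand{\sss}{\mathbf{ss}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Spec}{\operatorname{Spec}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{rmk*}{Remark}

\begin{document}

\title[Newton polygons of curves]{Newton polygons of curves and elements with finite Coxeter part}
\author{Claude}
\date{Autonomous unpublished manuscript}

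\begin{abstract}
Let $p$ be any prime. We show that every symmetric Newton polygon whose stratum in $\ca_g$ has codimension at most $g/3$ is the Newton polygon of a smooth curve of genus $g$ in characteristic $p$, and that its locus in $\cm_g$ has a component of the expected codimension. Every Ekedahl--Oort type of $p$-rank at least $g-n$ occurs once $g \ge n(n+1)/2$. Moreover, every principally polarized $p$-divisible group becomes the $p$-divisible group of a smooth curve after adding a large enough ordinary factor. To see this, we degenerate it to the group attached to an element with finite Coxeter part in an affine Weyl group. Hence, for curves of large $p$-rank, the intersections of Newton and Ekedahl--Oort strata are governed by affine Deligne--Lusztig varieties.
\end{abstract}

\maketitle

\section*{Introduction}

In \cite{HY}, He and Yang studied the elements with finite Coxeter part in an affine Weyl group, with a view to affine Deligne--Lusztig varieties and the reduction of Shimura varieties. That program was carried out in \cite{He1}, \cite{HNY} and many later papers. For the Siegel modular variety $\ca_g$, it describes which Newton polygons and Ekedahl--Oort types occur together, and in which dimension.

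Much less is known about which of these invariants occur for Jacobians of smooth curves; see the survey \cite{P1}. Faber and van der Geer \cite{FG} settled the case of the $p$-rank. Pries \cite{P2} proved that every Newton polygon of $p$-rank at least $g-4$ occurs. Further polygons come from curves with many automorphisms, under conditions on $p$; see for example \cite{GV}, \cite{LMPT} and \cite{Bl}. Pries and Ulmer \cite{PU} showed that every $BT_1$ group scheme is a direct factor of the $p$-torsion of a Jacobian, with a complement that is not prescribed. To our knowledge, it was not known whether a given Newton polygon or Ekedahl--Oort type occurs for a smooth curve, even if one may add arbitrarily many slopes $0$ and $1$.

In this paper, we show that the answer is yes, in every characteristic and for the whole $p$-divisible group. For Newton polygons we obtain all strata of codimension at most $g/3$. Since $\dim \cm_g=3g-3$, this range is optimal up to a constant factor for components of the expected codimension. The precise statement is Theorem \ref{main}.

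Smoothing stable curves by a dimension count is the method of \cite{FG}, \cite{P1} and \cite{P2}. The new point is to use many non-separating nodes. They change the $p$-divisible group only by an ordinary factor, while their smoothing parameters move it transversally to its central leaf. The variational formula behind this is an algebraic version of a formula of Fay and Yamada \cite{Fa}, \cite{Ya}. Elements with finite Coxeter part enter in Section 5, as degenerations of arbitrary $p$-divisible groups.

\section{The main theorem}

\subsection{} Let $k=\overline{\mathbb F}_p$, let $W=W(k)$ and let $\s$ be the Frobenius of $W$. A {\it module of genus $r$} is a free $W$-module $M$ of rank $2r$ with a $\s$-linear injection $F$ such that $V=pF\i$ preserves $M$, and with a perfect alternating form such that $\<Fx,Fy\>=p\s\<x,y\>$. These are the Dieudonn\'e modules of principally polarized $p$-divisible groups. Isomorphisms preserve the form and direct sums are orthogonal. We use the same terms over any algebraically closed extension of $k$.

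For a principally polarized abelian variety $B$ we set $M(B)=H^1_{\rm crys}(B)$, and for a smooth projective curve $C$ we set $M(C)=M(\mathrm{Jac}\, C)$. Let $\ord$ (resp. $\sss$) be the module of an ordinary (resp. supersingular) elliptic curve. Every module decomposes uniquely as $M^{ll} \oplus \ord^f$, where $F$ and $V$ are topologically nilpotent on $M^{ll}$. The integer $f$ is the {\it $p$-rank}.

\subsection{}\label{facts} A {\it Newton polygon of genus $r$} is a convex piecewise linear function $\xi$ on $[0,2r]$ with integral vertices and slopes in $[0,1]$, such that $\xi(0)=0$ and $\xi(2r-x)=\xi(x)+r-x$. Set
$$\d(\xi)=\sum_{x=1}^r \lceil \xi(x) \rceil, \qquad c(\xi)=2\sum_{x=1}^r \xi(x).$$
Neither number changes if we add an ordinary factor.

Let $\ca_r$ and $\cm_g$ be the moduli stacks over $k$ of principally polarized abelian varieties and of smooth curves, with $\cm_1=\ca_1$. Local statements about them refer to \'etale charts. The {\it leaf} through $B \in \ca_r(k)$ is the locus where the module is isomorphic to $M(B)$. We use the following results of Oort.

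(a) The locus in $\ca_r$ with Newton polygon $\xi$ has pure codimension $\d(\xi)$. Its closure is the locus where the Newton polygon lies on or above $\xi$. See \cite{O1} and \cite{O2}.

(b) A leaf with Newton polygon $\xi$ is locally closed and smooth, of pure codimension $c(\xi)$. See \cite{O4} and \cite{O5}.

(c) The closure of every Ekedahl--Oort stratum of $\ca_r$ contains a point with module $\sss^r$. See \cite{O3}.

\subsection{} Let $C \in \cm_g(k)$ have Newton polygon $\xi$, and let $\L$ be the leaf through its Jacobian. By (b), the preimage of $\L$ in $\cm_g$ has codimension at most $c(\xi)$ at $C$. We say that $C$ is {\it good} if equality holds. Every elliptic curve is good.

\begin{thm}\label{main}
Let $p$ be any prime and $0 \le n \le g$.

(1) Let $\xi$ be a Newton polygon of genus $g$ and $p$-rank $g-n$. If $g \ge 2\d(\xi)+n-2$, and in particular if $\d(\xi) \le g/3$, then $\xi$ is the Newton polygon of a good curve of genus $g$.

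(2) If $g \ge n(n+1)/2$, then every Newton polygon and every Ekedahl--Oort type of genus $g$ and $p$-rank at least $g-n$ occurs for a good curve of genus $g$.

(3) There is an integer $g_0(n,p)$ such that, for $g \ge g_0(n,p)$, every module of genus $g$ and $p$-rank at least $g-n$ is isomorphic to $M(C)$ for a good curve $C$.

In (1) and (2), the corresponding locus in $\cm_g$ has an irreducible component whose codimension is that of the stratum in $\ca_g$.
\end{thm}

\begin{rmk*}
For example, let $a, b$ be coprime with $0<a/b<1/2$. By (1), for every $g \ge ab+a+2b-3$ there is a smooth curve of genus $g$ whose slopes other than $0$ and $1$ are $a/b$ and $1-a/b$, each with multiplicity $b$. The bound in (2) is the one found by Benzo \cite{Be} for theta characteristics with $n$ sections on complex curves. The theorem says nothing about polygons of codimension much larger than $g$, such as the supersingular one.
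\end{rmk*}

\subsection{}\label{adlv} The Ekedahl--Oort types of genus $g$ are indexed by certain elements $w$ of the extended affine Weyl group of $\mathrm{GSp}_{2g}$. A Newton polygon $\xi$ corresponds to a $\s$-conjugacy class $[b]$. Let $X_w(b)$ be the associated affine Deligne--Lusztig variety in the affine flag variety. It is known that the strata of $w$ and $\xi$ in $\ca_g$ meet if and only if $X_w(b) \neq \emptyset$, and that their intersection then has codimension $c(\xi)-\dim X_w(b)$. See \cite{Vi}, \cite{GH} and \cite{He2}. These facts are used only in the following corollary.

\begin{cor}\label{cor}
Let $g \ge g_0(n,p)$ and let $\xi$ have $p$-rank at least $g-n$. There is a smooth curve of genus $g$ with Ekedahl--Oort type $w$ and Newton polygon $\xi$ if and only if $X_w(b) \neq \emptyset$. In this case, the locus of such curves has a component of codimension $c(\xi)-\dim X_w(b)$ in $\cm_g$.
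\end{cor}

\subsection{} Let us indicate why curves of compact type are not enough. The leaf of $\sss^n$ has codimension $n(n+1)/2$. A tree of $n$ supersingular elliptic curves offers only $2n-1$ directions normal to it: one for each component and one for each node. We will see that a non-separating node also offers such a direction, at the cost of one ordinary factor. So we can trade genus for transversality.

\section{Openness}

\subsection{}\label{matrices} Let $e_1, \cdots, e_r, f_1, \cdots, f_r$ be the standard symplectic basis of $W^{2r}$. Set $\cg=\Sp_{2r}(W)$ and $\mu=\mathrm{diag}(1_r, p 1_r)$. For $A \in \cg$, let $M_A$ be the module $W^{2r}$ with $F=A \mu \s$. Every module is of this form: choose a symplectic basis in which the $f_i$ span the Hodge filtration $VM/pM$.

Let $H \subset \cg$ be the subgroup of matrices whose upper right block is divisible by $p$. It acts on $\cg$ by $\gamma \cdot A=\gamma A \Phi(\gamma)\i$, where
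$$\Phi \begin{pmatrix} a & b \\ c & d \end{pmatrix}=\begin{pmatrix} \s(a) & V\i b \\ p \s(c) & \s(d) \end{pmatrix}$$
and $V$ is the Verschiebung of Witt vectors. The orbits are the isomorphism classes of modules.

We regard $\cg_N=\Sp_{2r}(W_N)$ as a smooth irreducible variety over $k$. The image $H_N$ of $H$ in $\cg_{N+1}$ is a smooth algebraic group acting on $\cg_N$. By \cite[Main Theorem A]{Va}, there is an integer $N(r)$ such that the isomorphism class of $M_A$ depends only on $A \bmod p^{N(r)}$. We always take $N \ge N(r)$. We give $\cg$ the inverse limit of the Zariski topologies. Then $\cg$ is irreducible.

\subsection{} Let $\Spec R$ be \'etale over $\ca_r$. Evaluating the Dieudonn\'e crystal on $W(R)$ gives a symplectic $W(R)$-module with Frobenius; see \cite{La}. Its symplectic bases adapted to the Hodge filtration form an $H$-torsor, and in such a basis $F=A \mu \s$ with $A \in \Sp_{2r}(W(R))$. We obtain a morphism $\ca_r \to [\cg_N/H_N]$, under which the leaves are the preimages of the orbits. The following is the symplectic analogue of the smoothness theorem of \cite{La}. We include a proof valid for all $p$.

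\begin{lem}\label{smooth}
The morphism $\ca_r \to [\cg_N/H_N]$ is smooth.
\end{lem}

\begin{proof}
Take a closed point, with matrix $A_0$. Lift the completed local ring to $W[[\tau]]$, with $\s(\tau)=\tau^p$ on the coordinates. Modulo $(\tau)^2$, Frobenius is constant in a horizontal basis, and the Hodge filtration is the universal Lagrangian deformation, by Grothendieck--Messing theory. So, to first order and in suitable coordinates, the matrix of the family is $\left(\begin{smallmatrix} 1 & [\tau] \\ 0 & 1 \end{smallmatrix}\right) A_0$, where $\tau$ is the generic symmetric matrix and $[\tau]$ is its entrywise Teichm\"uller lift.

The kernel of $W_N(k[\epsilon]) \to W_N(k)$ is $\bigoplus_{i<N} V^i[k\epsilon]$. Hence $\mathrm{Lie}\, \cg_N=\bigoplus_{i<N} \mathfrak g_i$, where each $\mathfrak g_i$ is a copy of $\mathfrak{sp}_{2r}$ stable under $\mathrm{Ad}(A_0)$. Write $\mathfrak g_i=\mathfrak p_i \oplus \mathfrak u_i$, where $\mathfrak u_i$ is the upper right block and $\mathfrak p_i$ consists of the other blocks. The Lie algebra of $H_N$ contains every $\mathfrak p_i$, and $\mathfrak u_i$ for $i \ge 1$. The map $d\Phi$ kills $\mathfrak p_i$ and sends $\mathfrak u_i$ to $\mathfrak u_{i-1}$. After right translation, the derivative of the orbit map is $Y \mapsto Y-\mathrm{Ad}(A_0) d\Phi(Y)$.

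The $\tau$-directions give $\mathfrak u_0$. By induction on $i$, they span every $\mathfrak g_i$ together with the image of this derivative. This is the required surjectivity on tangent spaces.
\end{proof}

\subsection{} We say that a module is {\it good} if it is isomorphic to $M(C)$ for a good curve $C$. A module $M$ of genus $r \le g$ is {\it $g$-good} if $M \oplus \ord^{g-r}$ is good. It is {\it stably good} if it is $g$-good for some $g$.

\begin{prop}\label{open}
(1) A curve $C$ is good if and only if $\cm_g \to [\cg_N/H_N]$ is flat at $C$.

(2) For $r \le g$, the $g$-good modules of genus $r$ form an open subset of $\cg$. Hence they define an open subset of $\ca_r$.
\end{prop}

\begin{proof}
Let $S$ be an \'etale chart of $\cm_g$. By base change we get an $H_N$-equivariant morphism $S' \to \cg_N$ of smooth varieties, where $S'$ is an $H_N$-torsor over $S$. Let $O$ be the orbit of $M(C)$. By Lemma \ref{smooth}, $O$ has the same codimension as the leaf. By homogeneity, the preimage of $O$ is flat over $O$. So $C$ is good if and only if the fibers have dimension $\dim S'-\dim \cg_N$ at the points above $C$. For a morphism of smooth varieties, this is equivalent to flatness. This proves (1).

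The flat locus is open and has open image. This gives (2) for $r=g$. The general case follows because adding $\ord^{g-r}$ is a continuous map on matrices.
\end{proof}

\subsection{}\label{codim} Let $Y$ be a locally closed $H_N$-stable subset of $\cg_N$, for instance the locus with a given Newton polygon, a given Ekedahl--Oort type, or both. Flat morphisms preserve local codimension. So Lemma \ref{smooth} and Proposition \ref{open} give the following.

(a) Let $C$ be a good curve and $B \in \ca_g(k)$, with $M(B) \cong M(C)$ in $Y$. Then the codimension at $C$ of the preimage of $Y$ in $\cm_g$ equals the codimension at $B$ of its preimage in $\ca_g$.

\section{Existence of good curves}

\subsection{}\label{raynaud} Let $C_0$ be a stable curve of genus $g$ with normalization $D$. Let $B$ be the product of the Jacobians of the components of $D$. Set $r=\dim B$ and $\Om=H^0(D, \o_D)$. For a node $z$, let $P_z, Q_z \in D$ be the two points above it.

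Let $R'$ be the universal deformation ring of $D$ with these marked points. Choose formal parameters $x_z, y_z$ along the marked sections. Gluing by the equations $x_z y_z=t_z$ gives the universal deformation $\cc$ of $C_0$, over $R=R'[[(t_z)_z]]$; see \cite{DM}. The singular fibers lie over the divisors $S_z=\{t_z=0\}$.

The group $\mathrm{Pic}^0(\cc/R)$ is semi-abelian. Its Raynaud extension is an extension of a principally polarized abelian scheme $\cb$ over $R$ by a torus, and the closed fiber of $\cb$ is $B$; see \cite[Ch. II]{FC}. We obtain a morphism
$$\beta: \Spec R \longrightarrow \ca_r.$$
Where all the $t_z$ vanish, $\beta$ is the product of the Torelli maps of the components of $D$.

Let $y$ be a geometric point of $\Spec R$ with $\cc_y$ smooth. By \cite[Ch. III, \S7]{FC}, the $p$-divisible group of its Jacobian has a self-dual filtration whose graded pieces are a multiplicative group, $\cb_y[p^\infty]$ and an \'etale group. Hence

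(a) $M(\cc_y) \cong M(\cb_y) \oplus \ord^{g-r}$.

\subsection{} The tangent space of $\ca_r$ at $B$ is the space of symmetric bilinear forms on $\Om$. For $P \in D$, let $\ev_P \in \Om^*$ be evaluation at $P$, which is well defined up to a scalar. We postpone the proof of the following key lemma to Section 4.

\begin{lem}\label{key}
(1) The image under $d\beta$ of the tangent space of $\Spec R'$ contains $\ev_P \otimes \ev_P$ for every $P \in D$.

(2) For every node $z$, the vector $d\beta(\partial/\partial t_z)$ is a nonzero scalar times
$$\ev_{P_z} \otimes \ev_{Q_z}+\ev_{Q_z} \otimes \ev_{P_z}.$$
\end{lem}

We will produce smooth curves by the following criterion.

\begin{lem}\label{crit}
Let $\L$ be the leaf through $B$ and $c$ be its codimension. Suppose that $C_0$ is singular and that $\beta\i(\L) \cap S_z$ has codimension $c$ in $S_z$ for every node $z$. Then $M(B)$ is $g$-good.
\end{lem}

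\begin{proof}
Since $\L$ is smooth, $\beta\i(\L)$ is cut out by $c$ equations in the regular local ring $R$. Let $Z$ be one of its components. Then $Z$ has codimension at most $c$, while $Z \cap S_z$ has codimension at least $c+1$. So $Z$ has codimension $c$ and lies in no $S_z$. Its generic point therefore corresponds to a smooth curve.

Let $Y \subset \cm_g$ be the locus with module $M(B) \oplus \ord^{g-r}$. By \S\ref{raynaud}(a), the preimage of $Y$ in $\Spec R$ is $\beta\i(\L)-\bigcup_z S_z$. As $\Spec R \to \overline{\cm}_g$ is flat, $Y$ has a component of codimension $c$. A general $k$-point of this component is a good curve.
\end{proof}

\subsection{} Now we add one elliptic curve at a time. Note that $2\xi(g)$ is an integer for any Newton polygon $\xi$ of genus $g$.

\begin{prop}\label{attach}
Let $M$ be a good module of genus $g$ with Newton polygon $\xi$, and set $d=2\xi(g)$. Then

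(1) $M \oplus \ord$ is good;

(2) $M \oplus \sss \oplus \ord^{d}$ is good.
\end{prop}

\begin{proof}
Let $C$ be a good curve with $M(C) \cong M$. Let $J$ be its Jacobian and $\L_J$ be the leaf through $J$. Set $c=c(\xi)$.

(1) Attach an ordinary elliptic curve to $C$ at one point $z$. The divisor $S_z$ is formally smooth over the deformation space of $C$, and $\beta\i(\L) \cap S_z$ is the preimage of $\L_J$. It has codimension $c$ because $C$ is good. Now apply Lemma \ref{crit}.

(2) Let $E$ be a supersingular elliptic curve and $\L$ be the leaf through $B=J \times E$. The Newton polygon of $B$ agrees with $\xi$ on $[0,g]$ and takes the value $\xi(g)+\frac12$ at $g+1$. So $\L$ has codimension $c+d+1$. We work in the spectrum of the universal deformation ring of $B$. Its tangent space is
$$T=T_0 \oplus T_1 \oplus T_2,$$
where $T_0$ and $T_2$ are the tangent spaces for $J$ and $E$, and $T_1=H^0(C,\o_C)^* \otimes H^0(E,\o_E)^*$.

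The automorphism group of the polarized $p$-divisible group of $E$ consists of the elements of norm one in the maximal order of the quaternion division algebra over $\mathbb Q_p$. It contains a cyclic group $\Gamma$ of order $p+1$, which acts on $\mathrm{Lie}\, E$ by a faithful character $\chi$. By the Serre--Tate theorem, $\Gamma$ acts on the deformation space of $B$, and it preserves $\L$. It acts on $T_i$ by $\chi^i$, and these three characters are distinct since $p+1 \ge 3$. So the normal space of $\L$ is $\cn_0 \oplus \cn_1 \oplus \cn_2$, where $\cn_i$ is a quotient of $T_i$.

As $|\Gamma|$ is prime to $p$, there are coordinates consisting of eigenfunctions of $\Gamma$ in which $\L$ is a coordinate subspace. The fixed locus $\Pi$ of $\Gamma$ is smooth with tangent space $T_0$. Hence it is the space of deformations of the form $J' \times E$. Moreover, $\L \cap \Pi$ is smooth of codimension $\dim \cn_0$ in $\Pi$. We first show that

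(a) $\L \cap \Pi=\L_J \times \{E\}$, and hence $\dim \cn_0=c$.

Suppose that $M' \oplus \sss \cong M \oplus \sss$. By the Krull--Schmidt theorem, $M' \cong M$ if we forget the forms. A given Dieudonn\'e module carries only finitely many polarizing forms up to isomorphism, since these forms make up a compact $p$-adic manifold on which the automorphism group acts with open orbits. Thus $\L \cap \Pi$ lies in a finite union of leaves with Newton polygon $\xi$, and has codimension at least $c$ in $\Pi$. It is smooth and contains $\L_J \times \{E\}$. So (a) holds.

Next we show that

(b) $\dim \cn_2=1$ and $\dim \cn_1=d$.

The Hasse--Witt map has constant rank on the reduced scheme $\L$, so its cokernel is locally free there. A nonzero vector of $T_2$ is a deformation $J \times E_\epsilon$ over $k[\epsilon]$. Since the Hasse invariant has simple zeros, the Hasse invariant of $E_\epsilon$ is a unit times $\epsilon$, and the cokernel is not free over $k[\epsilon]$. So $T_2$ is not tangent to $\L$, and $\dim \cn_2=1$. Now (b) follows from (a) and the codimension of $\L$.

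The functionals $\ev_P$ span $H^0(C,\o_C)^*$ and $C$ is irreducible. So we may choose distinct points $P_0, \cdots, P_d \in C$ such that any $d$ of the lines $\ev_{P_l} \otimes H^0(E, \o_E)^*$ span $\cn_1$. Glue these points to distinct points of $E$. We get a stable curve $C_0$ of genus $g+d+1$. Let $t_0, \cdots, t_d$ be the parameters of its nodes, and $j \in R'$ be the pullback of a parameter of the deformation space of $E$. Set
$$S^0=\{t_0=\cdots=t_d=j=0\}.$$
Then $S^0$ is formally smooth over the deformation space of $C$, and $\beta(S^0) \subset \Pi$. It remains to check that

(c) $\beta\i(\L) \cap \{t_i=0\}$ has codimension $c+d+1$ in $\{t_i=0\}$, for every $i$.

Among the coordinates that define $\L$, let $\varphi_1, \cdots, \varphi_d$ be those belonging to $\cn_1$, and $\varphi_0$ be the one belonging to $\cn_2$. They vanish on $\Pi$. So on $\{t_i=0\}$, the functions $\varphi_a \circ \beta$ lie in the ideal generated by $j$ and the $t_l$ with $l \neq i$.

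By Lemma \ref{key}(2) and the choice of the $P_l$, the vectors $d\beta(\partial/\partial t_l)$ with $l \neq i$ lie in $T_1$ and give a basis of $\cn_1$. A tangent vector of $\Spec R'$ on which $dj$ is nonzero maps into $T_0 \oplus T_2$, with nonzero component in $T_2$. So the linear parts of the $d+1$ functions $\varphi_a \circ \beta$ are independent. By Nakayama's lemma, these functions generate the above ideal.

Therefore $\beta\i(\L) \cap \{t_i=0\}$ is contained in $S^0$. By (a), it is the preimage of $\L_J$ in $S^0$, which has codimension $c$ in $S^0$ because $C$ is good. Since $S^0$ has codimension $d+1$ in $\{t_i=0\}$, (c) holds.

Now Lemma \ref{crit} gives (2).
\end{proof}

By (1), a $g$-good module is $g'$-good for all $g' \ge g$.

\subsection{} If we allow more nodes, then we may start from arbitrary curves.

\begin{prop}\label{factor}
Let $D$ be a disjoint union of smooth projective curves of positive genus, and $B$ be the product of their Jacobians. Then every direct summand of $M(B)$ is stably good.
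\end{prop}

\begin{proof}
We may assume that $r=\dim B \ge 2$. Choose $P_1, \cdots, P_r \in D$ such that the $\ev_{P_i}$ form a basis of $\Om^*$. Every component of $D$ contains one of these points. In any characteristic, the forms
$$\ev_{P_i} \otimes \ev_{P_i}, \qquad \ev_{P_i} \otimes \ev_{P_l}+\ev_{P_l} \otimes \ev_{P_i} \quad (i<l)$$
are a basis of the symmetric bilinear forms on $\Om$.

For each $i<l$, choose a general pair $(P,Q)$ with $P$ on the component of $P_i$ and $Q$ on the component of $P_l$. Spanning is an open condition. So the forms $\ev_P \otimes \ev_Q+\ev_Q \otimes \ev_P$ for these pairs, together with the $\ev_{P_i} \otimes \ev_{P_i}$, still span. Choose two such systems of pairs, with all points distinct, and glue each pair to a node. The resulting curve $C_0$ is connected and stable. Let $g$ be its genus.

If we omit any one node, a complete system remains. By Lemma \ref{key}, $d\beta$ is surjective on the tangent space of each $S_z$. So $\beta|_{S_z}$ is flat, and $M(B)$ is $g$-good by Lemma \ref{crit}.

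Let $M(B)=M \oplus M'$. By Proposition \ref{open}, the matrices $A$ such that $M \oplus M_A$ is $g$-good form a nonempty open set. By irreducibility, it meets the open set where $M_A$ is ordinary. So $M$ is $g$-good.
\end{proof}

\section{The key lemma}

In this section, we prove Lemma \ref{key}. The notation is that of \S\ref{raynaud}.

\subsection{} For a smooth curve, the codifferential of the Torelli map sends a pair of differentials to their product \cite{OS}. Evaluation at $P$ is a linear form on the quadratic differentials of $D$. So it is given by a tangent vector of $\Spec R'$, and this vector maps to $\ev_P \otimes \ev_P$. This proves (1).

\subsection{} The invariant differentials of $\cb$ form a direct summand $\o_\cb$ of $H^0(\cc, \o_{\cc/R})$, whose closed fiber is $\Om$. Let $\eta, \eta' \in \o_\cb$. The Kodaira--Spencer map of $\cb$ assigns to them a $1$-form $\kappa$ on $\Spec R$. At the closed point, $\kappa(\partial/\partial t_z)$ is the value of the bilinear form $d\beta(\partial/\partial t_z)$ on $(\eta, \eta')$.

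Over the locus of smooth fibers, the Kodaira--Spencer map of $\cb$ is the restriction of that of the Jacobian of $\cc$; see \cite[Ch. III, \S9]{FC}. Set $\theta=t_z \partial/\partial t_z$. This derivation preserves all the divisors $S_{z'}$, so it has a Kodaira--Spencer class $\mathrm{KS}(\theta) \in H^1(\cc, \o_{\cc/R}\i)$. By \cite{OS},

(a) $\kappa(\theta)=\pm \<\mathrm{KS}(\theta), \eta \eta'\>$,

\noindent where the pairing is Serre duality. Indeed, both sides lie in $R$ and they agree at the generic point.

\subsection{} Write $x, y, t$ for $x_z, y_z, t_z$. Away from the nodes, the family is pulled back from $R'$, so $\theta$ has an obvious lift there. At a node $z' \neq z$, lift $\theta$ so that it kills $x_{z'}$ and $y_{z'}$. At $z$, lift it by $x \mapsto x$ and $y \mapsto 0$. These lifts agree on all the punctured branches except the $x$-branch at $z$, where they differ by $x \partial/\partial x$. So this vector field represents $\pm\mathrm{KS}(\theta)$.

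Near $z$, write
$$\eta=\Big(a_0+\sum_{i \ge 1} (a_i x^i+b_i y^i)\Big) \frac{dx}{x} \qquad (a_i, b_i \in R),$$
and likewise for $\eta'$. Substituting $y=t/x$ and taking the residue, we get from (a) that
$$t\, \kappa(\partial/\partial t)=\pm\Big(a_0 a'_0+\sum_{i \ge 1} t^i (a_i b'_i+b_i a'_i)\Big).$$
Let $\mathfrak m$ be the maximal ideal of $R$. The reductions of $\eta$ and $\eta'$ are regular on $D$, so $a_0, a'_0 \in \mathfrak m$. Reading the equation modulo $\mathfrak m^2$ gives
$$\kappa(\partial/\partial t) \equiv \pm(a_1 b'_1+b_1 a'_1) \pmod{\mathfrak m}.$$
Modulo $\mathfrak m$, we have $a_1=\eta(P_z)$ and $b_1=-\eta(Q_z)$ in the parameters $x$ and $y$. This proves (2).

\section{Elements with finite Coxeter part}

\subsection{} Let $h \ge 1$. Let $K_h$ be the module with symplectic basis $e_1, \cdots, e_h$, $f_1, \cdots, f_h$ and
$$F e_i=e_{i+1}, \quad F f_i=p f_{i+1} \quad (i<h), \qquad F e_h=f_1, \quad F f_h=-p e_1.$$
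Its matrix represents the Coxeter element $s_1 s_2 \cdots s_h$ of the Weyl group of type $C_h$. Thus $K_h$ is attached to an element with finite Coxeter part in the sense of \cite{HY}. As noted there, such an element has finite order modulo the center. Accordingly, $K_h$ is supersingular.

We first find $K_h$ in a Jacobian. The use of Fermat quotients for this purpose is taken from \cite{PU}.

\begin{lem}\label{fermat}
The module $K_h^{\oplus n}$ is stably good for all $h, n \ge 1$.
\end{lem}

\begin{proof}
Set $m=p^h+1$ and let $C$ be the smooth projective model of $y^m=x(1-x)$. The differentials $y^i dx/(x(1-x))$ with $0<i<m/2$ form a basis of $H^0(C, \o_C)$. So, under the group of $m$-th roots of unity, $M(C)$ is a sum of eigenlines $L_i$, indexed by $i \in \mathbb Z/m$ with $2i \neq 0$. The line $L_i$ pairs only with $L_{-i}$. With a suitable sign in the indexing, $F L_i=L_{pi}$ for $0<i<m/2$, and $F L_i=p L_{pi}$ otherwise.

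The numbers $1, p, \cdots, p^{h-1}$ are less than $m/2$, and $p^h \equiv -1 \pmod m$. So $\bigoplus_{0 \le l<2h} L_{p^l}$ is a direct summand of $M(C)$. Choose a generator $e_1$ of $L_1$ and set $e_{i+1}=F e_i$, $f_1=F e_h$ and $f_{i+1}=p\i F f_i$. Then $F f_h=p u e_1$ for a unit $u$. By Lang's theorem, we may rescale $e_1$ so that $u=-1$.

The unit $\gamma=\<e_1, f_1\>$ then satisfies $\<e_i, f_i\>=\s^{i-1}(\gamma)$ and $\s^h(\gamma)=\gamma$. Rescaling $e_1$ by $a \in W(\mathbb F_{p^{2h}})^\times$ multiplies $\gamma$ by $a \s^h(a)$. The norm is surjective on units, so we may assume that $\gamma=1$. Thus the summand is $K_h$. Now apply Proposition \ref{factor} to $n$ copies of $C$.
\end{proof}

\subsection{} Next we show that every module degenerates to a power of $K_h$ after adding an ordinary factor. The family below is a block version of the normal form used by Oort \cite{O1} for $a$-number one.

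\begin{prop}\label{degen}
Let $n \ge 1$, $N=N(n)$ and $h=2(n+1)(N+1)$. Let $M=M^{ll}$ be a module of genus $n$. Then there is a continuous map $s \mapsto A_s$ from the affine line $k$ to $\Sp_{2nh}(W)$ such that
$$M_{A_0} \cong K_h^{\oplus n}, \qquad M_{A_s} \cong M \oplus \ord^{n(h-1)} \quad (s \neq 0).$$
\end{prop}

\begin{proof}
We first show that

(a) there is a row $v=(v_1, \cdots, v_n)$ of elements of $M$ such that $(v, -Vv)$ is a symplectic basis and $Fv+Vv=vT$ for a symmetric matrix $T$ over $W$.

Choose a Lagrangian in $M/pM$ transversal to the two Lagrangians $\ker F$ and $\ker V$. Lift it to a Lagrangian summand $L$ of $M$. Then $VL$ is isotropic and $M=L \oplus VL$. The sesquilinear form $\<x, -Vy\>$ on $L$ is perfect, so by Lang's theorem it has an orthonormal basis $v$. Since $F(-Vv)=-pv$, the matrix of $M$ in the basis $(v, -Vv)$ has second block column $\binom{-1}{0}$. Being symplectic, it equals $\left(\begin{smallmatrix} T & -1 \\ 1 & 0 \end{smallmatrix}\right)$ with $T$ symmetric. This proves (a).

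Now let $e_1, \cdots, e_h, f_1, \cdots, f_h$ be rows of $n$ vectors each, forming together a symplectic basis of $W^{2nh}$. Define $M_s$ by
\begin{align*}
F e_i&=e_{i+1} \quad (i<h), & F e_h&=f_1+[s]^2 e_1 T-[s]^{p+1} e_2, \\
F f_1&=p(f_2-[s]^{p+1} e_1), & F f_i&=p f_{i+1} \quad (1<i<h), \qquad F f_h=-p e_1.
\end{align*}
Its matrix $A_s$ is the matrix of $K_h^{\oplus n}$ multiplied on the left by $\left(\begin{smallmatrix} 1 & U \\ 0 & 1 \end{smallmatrix}\right)$. Here $U$ is the symmetric matrix with blocks $U_{11}=[s]^2 T$ and $U_{12}=U_{21}=-[s]^{p+1}$, and all other blocks zero. So $A_s$ is symplectic, its truncations depend algebraically on $s$, and $M_0=K_h^{\oplus n}$. From now on, let $s \neq 0$. We show that

(b) $M_s^{ll}$ has genus at most $n$.

This genus is the dimension of the $F$-nilpotent part $X$ of $M_s/VM_s$. As a $k[F]$-module, $X$ is generated by the images of the entries of $e_1$. In $X/F^h X$ we have $s^{p+1} F e_1=s^2 e_1 T$. So these $n$ images span $X/F^hX$ over $k$. Since $F$ is nilpotent on $X$ and $h>n$, it follows that $F^h X=0$. This proves (b).

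The operator $F$ is nilpotent on the $n$-dimensional space $M/VM$, so $F^{n+1} M \subset pM$. The same holds for $V$. Therefore

(c) $F^{h/2} M$ and $V^{h/2} M$ are contained in $p^{N+1} M$.

Set $x=[s]\i v$ and define a $W$-linear map $\pi: M_s \to M$ by
$$\pi(e_i)=F^{i-1} x, \qquad \pi(f_i)=-V^{h-i+1} x \quad (i \ge 2), \qquad \pi(f_1)=-V^h x-[s] V v.$$
One checks directly that $\pi F=F \pi$ on all the basis vectors other than those of $e_h$. For $e_h$, we have $F \pi(e_h)=F^h x$ and, by (a),
$$\pi(F e_h)=-V^h x+[s](vT-Vv-Fv)=-V^h x.$$
By (c), $\pi$ commutes with $F$ modulo $p^{N+1}$. Evaluating on the basis formed by the $F e_i$ and the $p\i F f_i$, we see that it also commutes with $V$ modulo $p^{N+1}$. So the reduction $\bar\pi: M_s \to M/p^{N+1}M$ kills the parts of slope $0$ and $1$.

The element of $\bigwedge^2 M_s$ dual to the form is $\sum_i e_i \wedge f_i$, where the wedge of two rows means the sum of the wedges of corresponding entries. Its image under $\pi$ is
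$$-\sum_{i=1}^h F^{i-1} x \wedge V^{h-i+1} x+v \wedge (-Vv).$$
In each term of the sum, one of the two exponents is at least $h/2$. By (c), the image is congruent modulo $p^{N+1}$ to $v \wedge (-Vv)$, which is the element dual to the form on $M$. In particular, $\bar\pi$ is surjective. By (b), it induces an isomorphism
$$M_s^{ll}/p^{N+1} M_s^{ll} \cong M/p^{N+1} M$$
that preserves $F$ and the forms.

Lift this to a symplectic isomorphism of $W$-modules $M_s^{ll} \to M$. It preserves the Hodge filtrations, since these are the kernels of $F$ modulo $p$. In corresponding adapted bases, the matrices of $M_s^{ll}$ and $M$ agree modulo $p^N$. By \S\ref{matrices}, $M_s^{ll} \cong M$.
\end{proof}

\section{Proof of the main theorem}

\subsection{} By Proposition \ref{attach}(1), the module $\ord^g$ is good for all $g$. So we may assume that $n \ge 1$.

We begin with (1). Write $\xi=\xi_0+\ord^{g-n}$, where $\xi_0$ has genus $n$ and no slope $0$, and $+$ denotes the union of slopes. Then $\d(\xi)=\sum_{x=1}^n \lceil \xi_0(x) \rceil$ and every term is at least $1$. In particular $n \le \d(\xi)$. So $\d(\xi) \le g/3$ implies the inequality in (1).

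For $1 \le r \le n$, let $\eta_r$ be the lower convex hull of the points
$$(x, \lceil \xi_0(x) \rceil), \qquad (2r-x, \lceil \xi_0(x) \rceil+r-x) \qquad (x=0, 1, \cdots, r).$$
This is a Newton polygon of genus $r$. We have $\eta_1=\sss$, $\eta_n=\xi_0$ and $\eta_r(r) \le \lceil \xi_0(r) \rceil$. For $r<n$, every vertex of $\eta_r+\sss$ is one of the points that define $\eta_{r+1}$. So $\eta_r+\sss$ lies on or above $\eta_{r+1}$.

Set $g_1=1$ and $g_{r+1}=g_r+2\eta_r(r)+1$. We show by induction that

(a) there is a $g_r$-good module with Newton polygon $\eta_r$.

This is clear for $r=1$. Adding an ordinary factor does not change the value of a Newton polygon at its midpoint. So (a) for $r$ and Proposition \ref{attach}(2) give a good curve of genus $g_{r+1}$ with Newton polygon $\eta_r+\sss+\ord^{g_{r+1}-r-1}$. By \S\ref{facts}(a), its Jacobian lies in the closure of the stratum of $\eta_{r+1}+\ord^{g_{r+1}-r-1}$. By Proposition \ref{open}, this stratum contains a point with good module. This proves (a).

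Finally,
$$g_n \le n+2\sum_{r=1}^{n-1} \lceil \xi_0(r) \rceil \le n+2\d(\xi)-2 \le g.$$
By Proposition \ref{attach}(1), the module given by (a) for $r=n$ is $g$-good. This proves (1).

\subsection{} The Newton polygon of $\sss^r$ takes the value $r/2$ at its midpoint. By Proposition \ref{attach}(2) and induction, $\sss^n$ is $g$-good for $g=1+2+\cdots+n$, and hence for all $g \ge n(n+1)/2$. For such $g$, the $g$-good locus in $\ca_n$ is an open set containing every point with module $\sss^n$. By \S\ref{facts}(a) and (c), it meets every Newton stratum and every Ekedahl--Oort stratum of $\ca_n$. Every Newton polygon or Ekedahl--Oort type of genus $g$ and $p$-rank at least $g-n$ is obtained from one of genus $n$ by adding $\ord^{g-n}$. This proves (2).

The assertion on codimensions in (1) and (2) follows from \S\ref{codim}(a).

\subsection{} For $1 \le r \le n$, let $h_r=2(r+1)(N(r)+1)$. By Lemma \ref{fermat}, there is an integer $g_0(n,p)$ such that $K_{h_r}^{\oplus r}$ is $g$-good for all $r \le n$ and all $g \ge g_0(n,p)$.

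Let $g \ge g_0(n,p)$ and let $M$ be a module of genus $g$ and $p$-rank $g-r$, with $1 \le r \le n$. Apply Proposition \ref{degen} to $M^{ll}$. By Proposition \ref{open}, the set of $s \in k$ such that $M_{A_s}$ is $g$-good is open. It contains $0$, so it contains some $s \neq 0$. Hence $M^{ll} \oplus \ord^{g-r}=M$ is good. This proves (3).

\subsection{} It remains to deduce Corollary \ref{cor}. If $X_w(b)=\emptyset$, then the two strata do not meet in $\ca_g$, so there is no such curve. Otherwise, choose a point $B$ on a component of largest dimension of their intersection. By (3), $M(B) \cong M(C)$ for a good curve $C$. By \S\ref{codim}(a) and \S\ref{adlv}, the locus in question has codimension $c(\xi)-\dim X_w(b)$ at $C$.

\begin{thebibliography}{LMPT}

\bibitem[Be]{Be} L. Benzo, \emph{Components of moduli spaces of spin curves with the expected codimension}, Math. Ann. 363 (2015).

\bibitem[Bl]{Bl} R. Blache, \emph{Generic ordinarity for abelian coverings of the projective line}, arXiv:2607.21033.

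\bibitem[DM]{DM} P. Deligne and D. Mumford, \emph{The irreducibility of the space of curves of given genus}, Publ. Math. IH\'ES 36 (1969).

\bibitem[FG]{FG} C. Faber and G. van der Geer, \emph{Complete subvarieties of moduli spaces and the Prym map}, J. Reine Angew. Math. 573 (2004).

\bibitem[FC]{FC} G. Faltings and C.-L. Chai, \emph{Degeneration of abelian varieties}, Springer, 1990.

\bibitem[Fa]{Fa} J. Fay, \emph{Theta functions on Riemann surfaces}, Lecture Notes in Math. 352, Springer, 1973.

\bibitem[GV]{GV} G. van der Geer and M. van der Vlugt, \emph{On the existence of supersingular curves of given genus}, J. Reine Angew. Math. 458 (1995).

\bibitem[GH]{GH} U. G\"ortz and X. He, \emph{Basic loci of Coxeter type in Shimura varieties}, Camb. J. Math. 3 (2015).

\bibitem[He1]{He1} X. He, \emph{Geometric and homological properties of affine Deligne--Lusztig varieties}, Ann. of Math. 179 (2014).

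\bibitem[He2]{He2} X. He, \emph{Hecke algebras and $p$-adic groups}, Current developments in mathematics 2015, Int. Press, 2016.

\bibitem[HNY]{HNY} X. He, S. Nie and Q. Yu, \emph{Affine Deligne--Lusztig varieties with finite Coxeter parts}, Algebra Number Theory 18 (2024).

\bibitem[HY]{HY} X. He and Z. Yang, \emph{Elements with finite Coxeter part in an affine Weyl group}, J. Algebra 372 (2012).

\bibitem[La]{La} E. Lau, \emph{Smoothness of the truncated display functor}, J. Amer. Math. Soc. 26 (2013).

\bibitem[LMPT]{LMPT} W. Li, E. Mantovan, R. Pries and Y. Tang, \emph{Newton polygon stratification of the Torelli locus in unitary Shimura varieties}, Int. Math. Res. Not. (2022).

\bibitem[O1]{O1} F. Oort, \emph{Newton polygons and formal groups: conjectures by Manin and Grothendieck}, Ann. of Math. 152 (2000).

\bibitem[O2]{O2} F. Oort, \emph{Newton polygon strata in the moduli space of abelian varieties}, in: Moduli of abelian varieties, Progr. Math. 195, Birkh\"auser, 2001.

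\bibitem[O3]{O3} F. Oort, \emph{A stratification of a moduli space of abelian varieties}, in: Moduli of abelian varieties, Progr. Math. 195, Birkh\"auser, 2001.

\bibitem[O4]{O4} F. Oort, \emph{Foliations in moduli spaces of abelian varieties}, J. Amer. Math. Soc. 17 (2004).

\bibitem[O5]{O5} F. Oort, \emph{Foliations in moduli spaces of abelian varieties and dimension of leaves}, in: Algebra, arithmetic, and geometry II, Progr. Math. 270, Birkh\"auser, 2009.

\bibitem[OS]{OS} F. Oort and J. Steenbrink, \emph{The local Torelli problem for algebraic curves}, in: Journ\'ees de g\'eom\'etrie alg\'ebrique d'Angers 1979, Sijthoff \& Noordhoff, 1980.

\bibitem[P1]{P1} R. Pries, \emph{Current results on Newton polygons of curves}, in: Open problems in arithmetic algebraic geometry, Int. Press, 2019.

\bibitem[P2]{P2} R. Pries, \emph{Some cases of Oort's conjecture about Newton polygons of curves}, Nagoya Math. J. 257 (2025).

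\bibitem[PU]{PU} R. Pries and D. Ulmer, \emph{Every $BT_1$ group scheme appears in a Jacobian}, Proc. Amer. Math. Soc. 150 (2022).

\bibitem[Va]{Va} A. Vasiu, \emph{Crystalline boundedness principle}, Ann. Sci. \'Ecole Norm. Sup. 39 (2006).

\bibitem[Vi]{Vi} E. Viehmann, \emph{Truncations of level 1 of elements in the loop group of a reductive group}, Ann. of Math. 179 (2014).

\bibitem[Ya]{Ya} A. Yamada, \emph{Precise variational formulas for abelian differentials}, Kodai Math. J. 3 (1980).

\end{thebibliography}

\end{document}
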